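\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1.25in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{innerthmrep}{Theorem}
\newenvironment{thmrep}[1]
  {\renewcommand\theinnerthmrep{#1}\innerthmrep}{\endinnerthmrep}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Mod}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\area}{area}

\title[Lengths of pants decompositions]{Lengths of pants decompositions\\ on random surfaces of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, with high probability, a Weil-Petersson random closed hyperbolic surface of large genus $g$ can be cut into pairs of pants along geodesics of length at most $g^{1/3}(\log g)^C$. The same holds for every surface whose Cheeger constant and systole are not too small. As an application of the method, we show that every closed hyperbolic surface has a pants decomposition of total length at most $g^{4/3}(\log 2g)^C$.
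\end{abstract}

\maketitle

\section{Introduction}

In this paper, we ask how short a pants decomposition of a random hyperbolic surface can be. Let $\Mod_g$ be the moduli space of closed oriented hyperbolic surfaces of genus $g\geq 2$, and let $\PP_g$ be the Weil-Petersson volume on $\Mod_g$, normalized to be a probability measure. A pants decomposition of $X\in\Mod_g$ is a set $\mathcal P$ of $3g-3$ disjoint simple closed geodesics. We measure it in two ways and set
\[ B(X)=\min_{\mathcal P}\max_{\gamma\in\mathcal P}\ell(\gamma),\qquad
   T(X)=\min_{\mathcal P}\sum_{\gamma\in\mathcal P}\ell(\gamma). \]
These are the \emph{Bers constant} and the \emph{total pants length} of $X$.

Mirzakhani and Petri \cite{MP} showed that the number of geodesics of bounded length on a random surface is asymptotically Poisson distributed. There are thus far too few of them to cut the surface into pants. In fact, Guth, Parlier and Young \cite{GPY} proved that $T(X)\geq g^{7/6-\varepsilon}$ with high probability. Our goal is to obtain upper bounds.

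\subsection*{New results}
In Section \ref{sec_longest} we prove:

\begin{thmrep}{\ref{thm_random}}
There is a constant $C$ such that for every $\varepsilon>0$,
\[ \lim_{g\to\infty}\PP_g\left[\,g^{1/6-\varepsilon}\leq B(X)\leq g^{1/3}(\log g)^C\,\right]=1. \]
\end{thmrep}

The lower bound is that of \cite{GPY}. The upper bound comes from a deterministic statement. Write $h(X)$ for the Cheeger constant of $X$ and $\sys(X)$ for its systole.

\begin{thmrep}{\ref{thm_cheeger}}
There is a constant $C$ with the following property. If $X\in\Mod_g$ and $h,\sigma\in(0,1]$ satisfy $h(X)\geq h$ and $\sys(X)\geq\sigma$, then
\[ B(X)\leq g^{1/3}\left(\frac{\log 2g}{h\sigma}\right)^C. \]
\end{thmrep}

By Buser's inequality \cite{Bus1}, this covers every family of surfaces whose spectral gap and systole are bounded away from zero. Some hypothesis is needed, because there are surfaces with $B(X)\geq\sqrt{6g}-2$ \cite[Chapter 5]{Bus2}. For the total length, no hypothesis is needed (Section \ref{sec_total}):

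\begin{thmrep}{\ref{thm_total}}
There is a constant $C$ such that for every $g\geq2$ and every $X\in\Mod_g$,
\[ T(X)\leq g^{4/3}(\log 2g)^C. \]
\end{thmrep}

\subsection*{Notes and references}
Bers \cite{Ber} proved that $B(X)$ is bounded in terms of the genus. Buser and Sepp\"al\"a \cite{BS} gave a bound that is linear in $g$, and Parlier \cite{Par1} improved it to $4\pi(g-1)$. Buser \cite{Bus2} conjectured that the maximum of $B$ on $\Mod_g$ is of order $\sqrt g$, which Balacheff and Parlier \cite{BP} confirmed for hyperelliptic surfaces. We know of no sublinear bound for random surfaces in the published literature. Theorem \ref{thm_random} places their Bers constant well below $\sqrt g$.

For a long time, the best general bound on $T(X)$ was quadratic in $g$; see \cite{CHM} for triangulated surfaces. The closest earlier result is a recent theorem of Parlier \cite{Par2}: $T(X)=O(g^{3/2}(\log g)^{3/2})$, and $X$ has a cut system of total length $O(g^{3/2}\sqrt{\log g})$. Every pants decomposition contains a cut system, so Theorem \ref{thm_total} lowers the exponent in both statements. It halves the gap to the exponent $7/6$ of \cite{GPY}.

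\subsection*{Idea of the proof}
As in Buser's argument, we remove pairs of pants one at a time by cutting along arcs. We model the surface by a graph with $n$ edges, and most of our arcs simply cross one edge. Each cut either merges two boundary curves or splits one. The difficulty is to find enough splits to keep every boundary curve of length about $\Lambda$.

The first ingredient is a supply of \emph{shortcuts}. An expanding surface contains a network in which any $n/(\log n)^{C}$ pairs of boundary points can be joined by short disjoint arcs. The way an arc rearranges the boundary curves depends only on its endpoints. So we may plan all shortcuts first and draw them at the very end. The network uses Valiant's two-phase routing \cite{Val}, and we find it with the shallow minor argument of Plotkin, Rao and Smith \cite{PRS}; see also \cite{KR}.

Since shortcuts are scarce, each has to pay for many ordinary cuts. If $\Lambda\gg\sqrt n$, this is easy: some two boundary curves share many edges, and we can cut all of these at once. The second ingredient replaces the square root by a cube root. The boundary curves are the vertices of a ribbon graph with about $n/\Lambda$ vertices and $n$ edges. If $\Lambda\gg n^{1/3}$, then either two curves again share many edges, or this graph contains two disjoint subgraphs of large average degree that are \emph{mirror images} of each other. We join corresponding vertices by shortcuts and cut corresponding edges in pairs. The symmetry forces the boundary curves to close up quickly. The mirror images come from a random bijection, an idea that Erd\H{o}s, Pach and Pyber \cite{EPP} used to find large isomorphic subgraphs in a graph; see also \cite{LLS}.

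What is left after these cuts is much smaller and again contains a network, so we conclude by induction. For Theorem \ref{thm_total}, we first cut an arbitrary surface into expanding pieces.

\subsection*{Remark}
We do not determine the true order of $B(X)$ or $T(X)$ on a random surface. Their exponents remain in $[1/6,1/3]$ and $[7/6,4/3]$ respectively. We have made no attempt to optimize the powers of the logarithm.

\section{Background}

Throughout, $c$, $C$ and $C'$ are positive absolute constants that may change from line to line. All surfaces are compact and oriented.

\subsection{Decompositions}
A \emph{decomposition} of a surface $Y$ is a finite set of disjoint simple closed curves that contains the boundary components and cuts $Y$ into spheres with at most three holes. The curves may be contractible or parallel. We use three elementary facts.
\begin{itemize}
\item If $Y$ is cut along disjoint closed curves, decompositions of the pieces combine into a decomposition of $Y$. A decomposition remains one when a boundary component is filled with a disk.
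\item Let $\alpha$ be a properly embedded arc. A regular neighborhood of $\alpha$ and the boundary components it meets is a pair of pants, whose complement is a copy of $Y$ cut along $\alpha$. So, if we cut along disjoint arcs one at a time, the boundary curves that appear along the way and a decomposition of the final surface form a decomposition of $Y$.
\item Given a decomposition of $X\in\Mod_g$, discard the contractible curves, keep one curve in each remaining homotopy class and pass to geodesics. The result is a pants decomposition.
\end{itemize}

\subsection{Ribbon graphs}
A \emph{ribbon graph} $G$ is a finite graph with a cyclic order on the half-edges at each vertex. A \emph{corner} is the gap between two consecutive half-edges. We write $S(G)$ for the thickening of $G$ and call its boundary components \emph{faces}. Every edge has a \emph{dual arc} that crosses its ribbon, and cutting along this arc amounts to deleting the edge. Two ribbon graphs are \emph{mirror images} if some graph isomorphism between them reverses all cyclic orders.

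Edges may carry nonnegative lengths. The length of a path in $S(G)$ is the length of its image under the natural retraction onto $G$. The length of a face is the sum of the lengths of its sides. The length of a curve in a decomposition is the minimal length in its free homotopy class. Deleting the edges one by one gives:

\begin{lem}\label{lem_trivial}
Let $G$ be a connected ribbon graph with at most $n$ edges, $n\geq1$, and total length $N$. Then $S(G)$ has a decomposition with at most $4n$ curves, each of length at most $2N$.
\end{lem}

\subsection{Cycles}\label{sec_cycles}
Fix finitely many disjoint pairs of points on $\partial Y$. Walk along $\partial Y$ in the positive direction. On reaching a point of a pair, \emph{jump} to the other point and continue in the positive direction. We call the resulting closed routes \emph{cycles}. Adding a pair merges two cycles or splits one.

If the pairs are the endpoints of disjoint arcs, then the cycles are the boundary components of $Y$ cut along those arcs, and each jump runs along one side of an arc. The cycles themselves depend only on the endpoints.

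\subsection{Random surfaces}
The Cheeger constant $h(X)$ is the infimum of
\[ \ell(\partial U)\,/\min\{\area(U),\area(X\setminus U)\} \]
over all subsurfaces $U\subset X$ with piecewise smooth boundary. We need three known results.

\begin{thm}\label{thm_known}
Let $\varepsilon>0$. Each of the following has $\PP_g$-probability tending to $1$ as $g\to\infty$:
\begin{enumerate}
\item $h(X)\geq \frac{\log 2}{\pi+\log 2}-\varepsilon$ \textup{\cite{Mir}};
\item $\sys(X)\geq1/\log g$ \textup{\cite{Mir,MP}};
\item $T(X)\geq g^{7/6-\varepsilon}$ \textup{\cite{GPY}}.
\end{enumerate}
\end{thm}

\section{Three lemmas on graphs}

\subsection{A network}

\begin{lem}\label{lem_network}
There is a constant $A$ such that for every integer $t\geq2$ there is a simple graph $Z_t$, with at most $At\log^3t$ edges and diameter at most $A\log t$, that has the following property. Give $Z_t$ any ribbon structure and choose at most $t$ disjoint pairs of points on $\partial S(Z_t)$, none on a dual arc. Then the pairs can be joined by disjoint arcs, each of which crosses dual arcs at most $A\log t$ times.
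\end{lem}

\begin{proof}
Choose $d$ with $8t\leq 2^d<16t$ and put $w=24(d+1)$. Start with the vertex set $\{0,1\}^d\times\{1,\ldots,w\}$. We call the sets $\{x\}\times\{1,\ldots,w\}$ \emph{classes}, and join two vertices if their classes are adjacent in the cube. Then add a binary tree of depth $O(d)$ whose leaves are these vertices. This is $Z_t$. The bounds on its size and diameter are clear.

The dual arcs cut $S(Z_t)$ into one disk per vertex. The disks of the inner vertices of the tree together form a disk, the \emph{hub}. Suppose we are given $2j\leq2t$ points. A leaf is \emph{blocked} if its disk contains one of them. A class is \emph{bad} if at least $w/2$ of its vertices are blocked. There are at most $4t/w$ bad classes.

For $x,z\in\{0,1\}^d$, let $\pi(x,z)$ be the sequence $x=u_0,\ldots,u_d=z$, where $u_i$ agrees with $z$ in the first $i$ coordinates and with $x$ in the others. If $x$ and $z$ are independent and uniform, every $u_i$ is uniform. Hence, for every class $u$ and for $z$ uniform,
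\begin{equation}\label{eq_load}
\sum_x\PP[u\in\pi(x,z)]\leq d+1.
\end{equation}
Call $x$ \emph{good} if $\pi(x,z)$ meets a bad class with probability at most $1/4$. Summing \eqref{eq_load} over the bad classes shows that at most $16(d+1)t/w<t$ classes fail to be good. A good class is not bad. So we can choose $2j$ good classes and an unblocked vertex in each. We call these vertices \emph{ports}.

First we connect the given points to the ports. From the points at a blocked leaf, draw nested arcs to the tree edge at that leaf and follow this edge to the hub. The boundary of the hub now carries $2j$ points and $2j$ edges that lead to ports. Somewhere a point is next to such an edge in the cyclic order. Join the two and repeat. This gives disjoint arcs from the given points to the ports, which we may draw so that each crosses $O(d)$ dual arcs.

The pairing of the points induces a pairing of the ports. For each pair, with classes $x$ and $y$, choose $z$ uniformly among the classes for which $\pi(x,z)$ and $\pi(y,z)$ both avoid the bad classes. At least half of all classes qualify. Make these choices independently, and extract from $\pi(x,z)\cup\pi(y,z)$ a simple path from $x$ to $y$. By \eqref{eq_load}, the number of these paths that meet a given class is a sum of independent indicators with mean at most $2(d+1)$. By Chernoff's bound, it is at least $12(d+1)=w/2$ with probability at most $2^{-12(d+1)}$. So we can fix a choice for which every class meets fewer than $w/2$ paths.

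A class that is not bad has more than $w/2$ unblocked vertices. The paths therefore lift to vertex-disjoint paths between the ports that use only unblocked vertices. These complete the arcs.
\end{proof}

\subsection{Networks in expanders}
Let $G$ be a graph whose edges have length at most $1$. We say that $G$ is \emph{$(t,\rho)$-wired} if it has a spanning forest whose trees $T_z$ are indexed by the vertices $z$ of $Z_t$, such that each tree has diameter at most $\rho$, and $T_z$ and $T_{z'}$ are joined by an edge whenever $z$ and $z'$ are adjacent in $Z_t$.

For a set $U$ of vertices, let $\partial U$ be the set of its neighbors outside $U$. Given $0<\varphi\leq1/3$, we call $G$ a \emph{$\varphi$-expander} if $|\partial U|\geq\varphi|U|$ whenever $U$ contains at most half of the vertices. The proof of the next lemma follows \cite{PRS}.

\begin{lem}\label{lem_wired}
There is a constant $A'$ such that the following holds. Let $G$ be a $\varphi$-expander with $v\geq2$ vertices and edges of length at most $1$. If $Z_t$ has at most $\varphi^2v/(A'\log v)$ edges, then $G$ is $(t,A'\varphi^{-1}\log v)$-wired.
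\end{lem}

\begin{proof}
Let $r=\lceil C\varphi^{-1}\log v\rceil$, with $C$ so large that every $(\varphi/8)$-expander with at most $v$ vertices has combinatorial diameter at most $r$. Such a $C$ exists because balls grow geometrically until they contain more than half of the vertices.

We first note that $|\partial U|\geq\varphi|U|/4$ whenever $|U|\leq2v/3$. Indeed, if $|U|>v/2$, then applying the hypothesis to the complement of $U\cup\partial U$ gives $|\partial U|\geq\varphi(v/3-|\partial U|)$, so $|\partial U|\geq\varphi v/4$.

Consider partitions of the vertex set into sets $P,J,M,W$ with these properties:
\begin{itemize}
\item $M$ is the disjoint union of trees $T_z$, for $z$ in some set of vertices of $Z_t$. Each $T_z$ has radius at most $r$ and at most $(r+1)\deg z$ vertices, and trees with adjacent indices are joined by an edge.
\item No edge joins $P$ to $W$, and $|J|\leq\varphi|P|/8$ and $|P|\leq2v/3$.
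\end{itemize}
One example has $W$ equal to the whole vertex set. For $A'$ large, we always have $|M|\leq\varphi v/100$. Since $\partial P\subset J\cup M$, we get $\varphi|P|/4\leq\varphi|P|/8+|M|$. Thus $|P|\leq v/12$, and $W$ is not empty.

Choose a partition with $|P|$ maximal and, subject to this, with as many trees as possible. Every tree has a neighbor in $W$, since otherwise we could move it to $P$. The graph induced on $W$ is a $(\varphi/8)$-expander, since otherwise we could move a violating set to $P$ and its neighbors in $W$ to $J$. So this graph has diameter at most $r$.

Suppose some $z$ has no tree. Take a breadth-first spanning tree of $W$. For each neighbor $z'$ of $z$ that has a tree, take the branch from the root to a neighbor of $T_{z'}$. The root and these branches form an admissible $T_z$, which contradicts maximality. So all trees are present. Finally, $G$ has diameter at most $r$, so attaching the other vertices along a shortest path forest gives trees of diameter at most $4r$.
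\end{proof}

\subsection{Mirror images}
The next lemma is the source of the exponent $1/3$.

\begin{lem}\label{lem_mirror}
Let $F\geq10$ be even. Let $H$ be a simple ribbon graph with at most $F$ vertices, all of degree at most $\Delta$, and with $E\geq4\Delta$ edges. Let $k\leq\Delta$ be a positive integer with $Fk^3\geq128\Delta^2$. Then $H$ has two vertex-disjoint subgraphs that are mirror images, have all degrees at most $k$, and have at least
\[ \frac{E^2}{8F^2k^2} \]
edges each.
\end{lem}

\begin{proof}
Add isolated vertices until there are exactly $F$. At every vertex, divide the half-edges into $k$ consecutive \emph{blocks}, possibly empty, of size at most $2\Delta/k$. Label the blocks by $\ZZ/k\ZZ$ in cyclic order.

Pair up the vertices by a uniformly random perfect matching. Independently in each pair, declare a random one of the two vertices to be \emph{left}, choose a uniform $a\in\ZZ/k\ZZ$, and match block $i$ of the left vertex with block $a-i$ of the other. A \emph{coincidence} is a pair of edges $uv$ and $u'v'$ such that $u$ and $v$ are left, $u'$ and $v'$ are their partners, and the half-edges of the two edges lie in matched blocks at both ends.

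There are at least $E(E-2\Delta)\geq E^2/2$ ordered pairs of vertex-disjoint edges, and two ways to match up the ends of each pair. Each of these is a coincidence with probability $1/(4(F-1)(F-3)k^2)$. So the expected number of coincidences is at least $E^2/(4F^2k^2)$.

Two coincidences \emph{conflict} if their left edges have half-edges in a common block. As $H$ is simple, a coincidence is determined by its left edge. So a conflict consists of edges $uv$, $uw$, $u'v'$, $u'w'$ on six distinct vertices, where the first two share a block at $u$ and the last two share a block at $u'$. There are at most $(2E\cdot2\Delta/k)^2$ such configurations. Each is a conflict with probability at most
\[ \frac{1}{8(F-1)(F-3)(F-5)k^3}\leq\frac{1}{F^3k^3}. \]
The expected number of conflicts is therefore at most
\[ \frac{16E^2\Delta^2}{F^3k^5}\leq\frac{E^2}{8F^2k^2}. \]

Hence there is an outcome in which at least $E^2/(8F^2k^2)$ coincidences remain after we discard one from each conflict. Their left edges form one subgraph and their other edges form a second one. Both use each block at most once. The matching of the blocks reverses the cyclic order, so the two subgraphs are mirror images.
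\end{proof}

\section{Sweeping a wired surface}

This section contains the main argument.

\begin{prp}\label{prp_sweep}
There is a constant $\lambda_0$ such that the following holds. Let $\lambda\geq\lambda_0$ and $\rho\geq1$, and let $R\geq\lambda^{20}$ and $n\geq1$ be integers with $\log n\leq\lambda$. Let $G$ be a connected ribbon graph with at most $n$ edges, all of length at most $1$. If $n>R^{30}$, assume that $G$ is $(\lceil n/R\rceil,\rho)$-wired. Set
\[ L=\rho R^{31}n^{1/3}, \]
and let $f$ be the length of the longest face of $G$. Then $S(G)$ has a decomposition with at most $10n$ curves, each of length at most $L+f$, and of total length at most $11nL$.
\end{prp}

\begin{proof}
We fix $\lambda$ and $R$ and use induction on $n$. For $n\leq R^{30}$, Lemma \ref{lem_trivial} suffices. So let $n>R^{30}$, and put
\[ t=\lceil n/R\rceil,\quad \delta=\lceil A\lambda\rceil,\quad M=R^2,\quad k=R^{15},\quad \Lambda=\lceil kn^{1/3}\rceil. \]
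Note that $R^{15}\leq\Lambda\leq2n/R^5$. We take $\lambda_0$ large enough for all the inequalities below.

\medskip\noindent\emph{Step 1: chords, shortcuts and weights.}
For each edge $zz'$ of $Z_t$, choose an edge of $G$ between $T_z$ and $T_{z'}$. We call these the \emph{network edges}. The trees $T_z$, together with the network edges of a breadth-first spanning tree of $Z_t$, form a spanning tree of $G$ of diameter at most $C\lambda\rho$.

Let $\cB$ be the set of arcs dual to the edges outside this spanning tree. These arcs cut $S(G)$ into a single disk, and:
\begin{itemize}
\item[(L)] A closed curve that crosses $\cB$ at most $j$ times is homotopic to a curve of length at most $C\lambda\rho j$. An arc that crosses $\cB$ at most $j$ times is homotopic, with fixed endpoints, to a path of length at most $C\lambda\rho(j+1)$.
\end{itemize}
The arcs of $\cB$ that are not dual to network edges are called \emph{chords}. Cutting $S(G)$ along all chords gives a thickening of $Z_t$, in which the trees $T_z$ play the role of the vertices. So Lemma \ref{lem_network} gives:
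\begin{itemize}
\item[(R)] Any $t$ or fewer disjoint pairs of points on $\partial S(G)$, none on a dual arc, can be joined by disjoint arcs that avoid all chords and cross $\cB$ at most $\delta$ times each.
\end{itemize}

We will build a list of disjoint pairs of points on $\partial S(G)$. Each entry is either the pair of endpoints of a chord, in which case we say that the chord is \emph{cut}, or a pair of new points off the dual arcs, which we call a \emph{shortcut}. At each stage, the list so far determines cycles as in Section \ref{sec_cycles}. The \emph{weight} of a cycle is the number of endpoints of uncut arcs of $\cB$ on it, plus $\delta$ times the number of its jumps along shortcuts.

As long as there are at most $t/10$ shortcuts, the total weight of all cycles is at most $2n+\delta t/5\leq3n$. We will see that this number of shortcuts is never exceeded. We also use the following operation:
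\begin{itemize}
\item[(S)] A cycle of weight $W>\Lambda$ can be split into cycles of weight at most $\Lambda$ using at most $4W/\Lambda$ shortcuts, without creating any cycle of weight more than $W$.
\end{itemize}
Indeed, put a shortcut across a stretch of the cycle whose weight lies between $\Lambda/2$ and $\Lambda/2+\delta$. One of the two new cycles has weight at most $\Lambda/2+2\delta\leq\Lambda$. The other has weight at most $W-\Lambda/2+\delta\leq W-\Lambda/4$. Now repeat.

\medskip\noindent\emph{Step 2: heavy faces.}
At the start, the cycles are the faces of $G$. We split those of weight $W>\Lambda$ dyadically, much as in \cite{BPS}.

Divide such a face into at most $3W/\Lambda$ intervals of weight at most $\Lambda-\delta$. Make these the leaves of a balanced binary tree, in which each inner node is the union of its two children. Put a shortcut across every interval in this tree, starting from the root, with the endpoints for each child slightly inside those for its parent.

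Every cycle that appears consists of at most one interval of the tree and at most three jumps. Every interval occurs in at most two such cycles, and every point of the face lies in at most $C\lambda$ intervals. At the end, all cycles have weight at most $\Lambda$. Over all faces, we have used at most $12n/\Lambda$ shortcuts.

\medskip\noindent\emph{Step 3: two moves.}
Suppose that all cycles have weight at most $\Lambda$ and that more than $n/R$ chords are uncut. We claim that we can extend the list so that:
\begin{itemize}
\item[(a)] some number $m\geq1$ of chords are cut and at most $8m/M$ shortcuts are added;
\item[(b)] every cycle that appears has weight at most $Ck\lambda\Lambda$;
\item[(c)] at the end, all cycles again have weight at most $\Lambda$.
\end{itemize}

Suppose first that some set of cycles, of total weight at most $2\Lambda$, carries both endpoints of at least $M$ uncut chords. Cut all these chords. This only rearranges the cycles in the set, and does not increase their total weight. At most one of the resulting cycles has weight more than $\Lambda$, and (S) splits it with at most $8$ shortcuts. So (a)--(c) hold.

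Now suppose that there is no such set. Call a cycle \emph{large} if its weight exceeds $\Lambda/M$, and \emph{small} otherwise. Let $F$ be an even integer between $3nM/\Lambda$ and $4nM/\Lambda$. There are at most $F$ large cycles. By our assumption:
\begin{itemize}
\item fewer than $M$ uncut chords have both endpoints on small cycles;
\item fewer than $M$ join a given large cycle to itself or to small cycles;
\item fewer than $M$ join two given large cycles.
\end{itemize}
So at least $n/R-M(F+1)\geq n/(2R)$ uncut chords join distinct large cycles. Keep one for each pair of cycles that is joined in this way. We obtain a simple graph $H$, whose vertices are the large cycles, with
\[ E\geq\frac{n}{2RM}=\frac{n}{2R^3} \]
edges. The order of the endpoints along the cycles makes $H$ a ribbon graph, and its degrees are at most $\Lambda$.

We have $E\geq4\Lambda$, and $Fk^3\geq3nMk^3/\Lambda\geq128\Lambda^2$ because $\Lambda^3\leq8k^3n$. So Lemma \ref{lem_mirror} applies with $\Delta=\Lambda$. It gives disjoint mirror images $H_1,H_2\subset H$, which we take without isolated vertices, with degrees at most $k$. Since $F^3\leq64n^2M^3/k^3$, each has at least
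\begin{equation}\label{eq_many}
\frac{E^2}{8F^2k^2}\geq F\cdot\frac{k}{2048R^{12}}\geq MF
\end{equation}
edges. Let $e_1,e_2,\ldots$ be the edges of $H_1$, and let $e_1',e_2',\ldots$ be the corresponding edges of $H_2$.

A corner of $H_1$ is a stretch of a cycle between consecutive endpoints of edges of $H_1$, and it corresponds to a corner of $H_2$. At each vertex of $H_1$ we \emph{mark} one corner, in a way specified below. We add a shortcut from a point of each marked corner to a point of the corresponding corner of $H_2$. Then we cut $e_1,e_1',e_2,e_2',\ldots$, in this order.

Consider the moment when $e_1,e_1',\ldots,e_i,e_i'$ have been cut, where $i\geq0$. Without the new shortcuts, the cycles that meet $H_1$ would be cyclic sequences of corners of $H_1$. We call these the \emph{$i$-faces}. Since $H_2$ is the mirror image of $H_1$, the cycles that meet $H_2$ would be the corresponding sequences of corners of $H_2$, \emph{in reverse order}.

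Now take the new shortcuts into account. A cycle that leaves a marked corner of $H_1$ follows its $i$-face to the next marked corner, and jumps to $H_2$. There it runs through the corresponding corners in reverse order. The first shortcut it meets is therefore the one that leads back to its starting point. So every cycle that meets $H_1\cup H_2$ is of one of two kinds:
\begin{itemize}
\item an $i$-face without marks, or its mirror image;
\item the union of a stretch of an $i$-face between consecutive marks, the mirror image of this stretch, and two jumps.
\end{itemize}

Choose the marks uniformly and independently. Take a set of $j$ corners, of which $j_u$ lie at the vertex $u$. It contains no mark with probability
\[ \prod_u\Big(1-\frac{j_u}{\deg_{H_1}u}\Big)\leq e^{-j/k}. \]
There are at most $n+1$ values of $i$ and at most $2n$ corners. So, for $j=\lceil4k\lambda\rceil$, we can choose the marks such that for no $i$ does an $i$-face contain $j$ consecutive distinct unmarked corners.

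Each corner has weight at most $\Lambda$. Hence the cycles just described have weight at most $Ck\lambda\Lambda$. When $e_i$ is cut but $e_i'$ is not, the weights are at most twice as large. While the new shortcuts are being added, they are at most $2\Lambda+2\delta$. This proves (b).

Finally we apply (S) to restore (c). In all, this move uses at most $F+12n/\Lambda\leq2F$ shortcuts. By \eqref{eq_many} it cuts at least $2MF$ chords. This proves (a), and the claim.

We repeat these moves until at most $n/R$ chords are uncut. The total number of shortcuts is at most
\[ 12n/\Lambda+8n/M\leq t/10. \]

\medskip\noindent\emph{Step 4: drawing the arcs.}
Put $n'=\lfloor n/\sqrt R\rfloor$ and $t'=\lceil n'/R\rceil$. Then $Z_{t'}$ has at most $At'\lambda^3\leq t/4$ edges. Choose a short interval $I\subset\partial S(G)$ that contains no endpoint of a dual arc or of a shortcut. We apply (R) once, to all of the following pairs:
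\begin{itemize}
\item the shortcuts;
\item for each shortcut, the two points immediately to either side of one of its endpoints, each paired with a new point of $I$ (we call the resulting arcs \emph{lifelines});
\item one pair of points of $I$ for each edge of $Z_{t'}$, where the points that belong to the same vertex of $Z_{t'}$ are consecutive in $I$.
\end{itemize}
There are at most $3t/10+t/4\leq t$ pairs. We move the endpoints that belong to each vertex of $Z_{t'}$ together, just off the boundary. The arcs of the third kind then form an embedded copy $Z'$ of $Z_{t'}$.

The cut chords and the shortcuts are now disjoint arcs. Cut $S(G)$ along them in the order of the list, and call the resulting surface $Y'$. We do not cut along the lifelines or $Z'$. The boundary curves that appear along the way are the cycles of Steps 2 and 3. Each of them, pushed into the interior, crosses $\cB$ at most as many times as its weight.

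\medskip\noindent\emph{Step 5: the remaining surface is wired.}
The shortcuts divide the uncut arcs of $\cB$ into a family $\cB'$ of at most
\[ n/R+At\lambda^3+\delta t\leq Cn\lambda^3/R \]
arcs. These cut $Y'$ into disks, and each boundary component of $Y'$ carries at most $\Lambda$ of their endpoints.

Every point of $Y'\setminus\cB'$ can be joined to $I$ by a path in $Y'$ that crosses $\cB'$ at most $2\delta$ times. Indeed, follow a path to $I$ in the disk $S(G)\setminus\cB$. If it runs into a shortcut, follow the side of that shortcut to the start of a lifeline, and then follow the lifeline. In particular, $Y'$ is connected.

Let $\Gamma\subset Y'$ be the graph formed by $\partial Y'$, by a parallel copy of each arc of $\cB'$ on each of its two sides, by $Z'$, and by a short edge from one vertex of $Z'$ to $I$. Give each edge of $\Gamma$ a length equal to its number of crossings with $\cB'$, which is $0$ or $1$. The edges of $Z'$ cross $\cB'$ at most $\delta$ times each, so $\Gamma$ has at most $Cn\lambda^3/R\leq n'$ edges.

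The graph $\Gamma$ is connected and its complementary regions are disks. So $Y'$ is obtained from $S(\Gamma)$ by filling in some faces. These faces have length $0$ or $2$. The other faces of $\Gamma$ are the boundary components of $Y'$, and have length at most $\Lambda$.

The part of $\Gamma$ inside any one component of $Y'\setminus\cB'$ is connected and has length zero. Hence every vertex of $\Gamma$ is within distance $2\delta$ of $Z'$ in $\Gamma$. Now $Z'$ is a subdivision of $Z_{t'}$ in which every edge has become a path of length at most $\delta$. Remove one edge of $\Gamma$ from each of these paths, and attach the vertices outside $Z'$ along a shortest path forest. This shows that $\Gamma$ is $(t',6\delta)$-wired.

\medskip\noindent\emph{Step 6: the lengths.}
By induction, $S(\Gamma)$, and hence $Y'$, has a decomposition with at most $10n'$ curves. Each of them is homotopic to a curve that crosses $\cB$ at most
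\[ 6\delta R^{31}(n')^{1/3}+\Lambda\leq C\lambda R^{31-1/6}n^{1/3} \]
times. By (L), their lengths in $G$ are at most $C\lambda^2R^{-1/6}L\leq L$. Together with the faces of $G$ and the cycles of Steps 2 and 3, they form a decomposition of $S(G)$. It has at most $2n+2(n+t)+10n'\leq10n$ curves.

By (b) and (L), the cycles of Step 3 have length at most
\[ C\lambda\rho\cdot k\lambda\Lambda\leq C\lambda^2\rho R^{30}n^{1/3}\leq L. \]
A cycle of Step 2 consists of at most one interval of a face and at most three shortcuts. By (L), the shortcuts contribute at most $C\lambda\rho\delta\leq L$ to its length. So all curves have length at most $L+f$.

The faces have total length at most $2n$. Hence the faces and the intervals in the cycles of Step 2 have total length at most $C\lambda n\leq nL$. So the total length of the decomposition is at most $11nL$.
\end{proof}

\begin{cor}\label{cor_expander}
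There is a constant $C$ such that the following holds. Let $G$ be a ribbon graph with $v$ vertices and $n$ edges of length at most $1$, where $1\leq n\leq4v$. Suppose that $G$ is a $\varphi$-expander whose faces have length at most $f$. Then $S(G)$ has a decomposition in which
\begin{enumerate}
\item every curve has length at most $f+Cn^{1/3}(\varphi^{-1}\log 2n)^C$, and
\item the total length is at most $Cn^{4/3}(\varphi^{-1}\log2n)^C$.
\end{enumerate}
\end{cor}

\begin{proof}
Take $\lambda=\lambda_0+\log n$, $R=\lceil(\lambda/\varphi)^{20}\rceil$ and $\rho=A'\lambda/\varphi$. If $n>R^{30}$, then $t=\lceil n/R\rceil\leq8v/R$. So $Z_t$ has at most $8Av\lambda^3/R\leq\varphi^2v/(A'\log v)$ edges, and $G$ is $(t,\rho)$-wired by Lemma \ref{lem_wired}. Now apply Proposition \ref{prp_sweep}.
\end{proof}

\section{The longest curve}\label{sec_longest}

\begin{thm}\label{thm_cheeger}
There is a constant $C$ with the following property. If $X\in\Mod_g$ and $h,\sigma\in(0,1]$ satisfy $h(X)\geq h$ and $\sys(X)\geq\sigma$, then
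\[ B(X)\leq g^{1/3}\left(\frac{\log 2g}{h\sigma}\right)^C. \]
\end{thm}

\begin{proof}
Take a maximal $(\sigma/10)$-separated subset of $X$, with $v$ points. Each Voronoi cell contains a disk of radius $\sigma/20$ and lies in an embedded disk of radius $\sigma/10$. So the cells have areas comparable to $\sigma^2$, and $6g\leq v\leq Cg/\sigma^2$.

Let $G$ be the Delaunay graph. Its edges have length at most $\sigma/5$, and its complementary regions are polygons. A packing argument bounds both its degrees and the number of sides of these polygons by an absolute constant. By Euler's formula, it has $n\leq3v+6g-6\leq4v$ edges.

Let $U$ be a set of at most $v/2$ vertices. The union of the corresponding cells and its complement both have area at least $c\sigma^2|U|$. So their common boundary has length at least $ch\sigma^2|U|$. This boundary consists of Voronoi edges of length at most $\sigma/5$, one for each edge of $G$ that leaves $U$. Since the degrees are bounded, $G$ is a $(ch\sigma)$-expander.

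Corollary \ref{cor_expander} gives a decomposition of $S(G)$, and hence of $X$, whose curves have length at most $Cn^{1/3}(\log(2n)/(ch\sigma))^C$. As $n\leq Cg/\sigma^2$ and $\log2g\geq\log4>1$, the theorem follows after increasing $C$.
\end{proof}

\begin{thm}\label{thm_random}
There is a constant $C$ such that for every $\varepsilon>0$,
\[ \lim_{g\to\infty}\PP_g\left[\,g^{1/6-\varepsilon}\leq B(X)\leq g^{1/3}(\log g)^C\,\right]=1. \]
\end{thm}

\begin{proof}
By Theorem \ref{thm_known}, with probability tending to $1$ we may apply Theorem \ref{thm_cheeger} with $h=1/6$ and $\sigma=1/\log g$. This gives the upper bound. The lower bound follows from Theorem \ref{thm_known}(3), because $T(X)\leq(3g-3)B(X)$.
\end{proof}

\section{The total length}\label{sec_total}

We now remove the expansion hypothesis. The \emph{rank} of a connected graph is its first Betti number.

\begin{prp}\label{prp_total}
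There are constants $C_1,C_2$ such that for every connected ribbon graph $G$ of rank $r$ and total length $N$, the surface $S(G)$ has a decomposition of total length at most
\[ C_1N(r+1)^{1/3}\log^{C_2}(r+3). \]
\end{prp}

\begin{proof}
We use induction on $r$. We may prune leaves, suppress vertices of degree two, and split vertices of degree more than three using edges of length zero. So we may assume that $G$ has degrees at most three and at most $3r$ edges. For $r\leq200$, Lemma \ref{lem_trivial} then gives the result if $C_1$ is large.

Let $r>200$. The case $N=0$ is trivial, so we rescale to have $N=r$. After subdividing, $G$ has at most $4r$ vertices and at most $4r$ edges, all of length at most $1$.

Put $\varphi=10^{-4}/\log(4r)$ and apply the usual expander decomposition. As long as some component has a set $U$ of at most half of its vertices with $|\partial U|<\varphi|U|$, delete the at most $3\varphi|U|$ edges that leave $U$. A vertex lies in such a set at most $\log_2(4r)$ times, since the size of its component is at least halved each time. So we delete at most
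\[ 3\varphi\cdot4r\log_2(4r)\leq r/500 \]
edges. The remaining components $G_i$ are $\varphi$-expanders. By Corollary \ref{cor_expander}(2), the surfaces $S(G_i)$ have decompositions of combined length at most
\begin{equation}\label{eq_clusters}
C'r^{4/3}\log^{C_2}(r+3)
\end{equation}
for suitable absolute constants $C'$ and $C_2$. This fixes $C_2$.

Let $K\subset S(G)$ be the graph formed by $\partial S(G)$ and the arcs dual to the deleted edges. The complement of a regular neighborhood $S(K)$ of $K$ is a copy of the union of the surfaces $S(G_i)$. The dual arcs have length zero, so $K$ has total length $2N$. Each component of $K$ has rank $r'\leq r/500+1$, so that $r'+1\leq(r+1)/64$. By induction, $S(K)$ has a decomposition of total length at most
\[ C_1\cdot2N\left(\frac{r+1}{64}\right)^{1/3}\log^{C_2}(r+3)
   =\frac{C_1}{2}N(r+1)^{1/3}\log^{C_2}(r+3). \]
The length of a curve in $G$ is at most its length in $K$. Adding \eqref{eq_clusters} therefore completes the induction, provided that $C_1\geq2C'$.
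\end{proof}

\begin{thm}\label{thm_total}
There is a constant $C$ such that for every $g\geq2$ and every $X\in\Mod_g$,
\[ T(X)\leq g^{4/3}(\log 2g)^C. \]
\end{thm}

\begin{proof}
By \cite[Theorem 4.5.2]{Bus2}, $X$ can be divided into geodesic triangles and annular pieces, each with at most three sides, such that all sides have length at most $\log4$ and all pieces have area at least $0.19$. The sides form a graph with $O(g)$ edges and total length $O(g)$, whose complementary regions are disks and annuli.

Apply Proposition \ref{prp_total} to each component of this graph. Each has rank $O(g)$, so we obtain a decomposition of $X$ of total length $O(g^{4/3}\log^{C_2}(2g))$. Passing to a pants decomposition does not increase the total length. Since $\log 2g\geq\log4>1$, the implied constant can be absorbed into the exponent.
\end{proof}

\end{document}
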